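\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conventions}{Conventions}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\CC}{\mathbb{C}}
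\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}

\title{A converse to modularity for Landau--Ginzburg threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Calabi--Yau Landau--Ginzburg threefold with a type III fibre at infinity, all of whose other singular fibres have Du Val singularities or unipotent monodromy. We construct from it a Gorenstein canonical Fano threefold. The very general anticanonical surface of this threefold is Dolgachev--Nikulin dual to the fibres of the superpotential, and its degree is the number of triple points at infinity. The construction needs no Laurent polynomial, no toric degeneration, and no list of Fano threefolds. It uses only the period map, so it also produces Fano threefolds from rational curves in orthogonal modular varieties. As an application, we extend three-dimensional Batyrev duality, at the level of lattices, beyond toric varieties.
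\end{abstract}

\maketitle

\section{Introduction}

\subsection{Recovering a Fano threefold from its mirror}

Mirror symmetry attaches to a Fano threefold a pencil of K3 surfaces, its Landau--Ginzburg model. Much of the interest in this correspondence comes from the hope that it can be run backwards, so that Fano varieties can be found by looking for their mirrors. Three lines of work bear on this problem.

\begin{itemize}
\item[-] \textbf{Modularity} (e.g.,~\cite{Gol07,DHKOP}). Golyshev observed that the mirrors of Fano threefolds of Picard rank one are governed by modular curves. Doran, Harder, Katzarkov, Ovcharenko, and Przyjalkowski treated higher rank. Going through the Mori--Mukai list, they proved that the fibres of the standard mirror of \(X\) are Dolgachev--Nikulin dual to the anticanonical surfaces of \(X\). For very ample \(-K_X\), they deduced that the dual moduli space of K3 surfaces is ruled by curves through a type III boundary point. They asked how such rulings relate to the classification of semi-Fano threefolds.

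\item[-] \textbf{Laurent polynomials} (e.g.,~\cite{CKP19,CHP}). If the mirror is a suitable Laurent polynomial, one can try to smooth the toric variety of its Newton polytope. Laurent inversion does this in many examples, and Corti--Hacking--Petracci do it for Gorenstein toric threefolds with admissible Minkowski data. The Gross--Siebert programme~\cite{GS22} gives formal mirror families without a torus chart. We do not know of a determination of their singularities and Picard lattices in the present setting.

\item[-] \textbf{Derived categories} (e.g.,~\cite{Bri08,BB17,NV}). By Bridgeland's theorem, loops in the dual moduli space act on the derived category of a K3 surface. A full exceptional collection on a Fano threefold gives a relation between spherical twists on an anticanonical surface. Conversely, spherical objects can be glued to a category that behaves like a noncommutative variety with an anticanonical divisor, a point of view due to Seidel~\cite{Sei17}. See~\cite{LO} for recent work on noncommutative Fano threefolds.
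\end{itemize}

We use the third circle of ideas to prove a converse to the first.

\subsection{From Landau--Ginzburg threefolds to Fano threefolds}

\begin{definition}\label{definition:LG}
A \emph{Landau--Ginzburg threefold} \((Z,D,\mathsf f)\) is a smooth projective threefold \(Z\) with a morphism \(\mathsf f\colon Z\to\PP^1\) whose general fibre is a K3 surface, such that \(D=\mathsf f^*(\infty)\) is a reduced simple normal crossings anticanonical divisor with at least one triple point. We call it \emph{mild} if every singular fibre either has only Du Val singularities or has unipotent monodromy on \(H^2\).
\end{definition}

Landau--Ginzburg threefolds are thus the tame compactified Calabi--Yau models of~\cite{KKP17,DHKOP} with a type III fibre at infinity. Let \(L_Z\) be the lattice of monodromy invariants in the second cohomology of a smooth fibre, that is, the saturation of the image of \(H^2(Z,\ZZ)\). Put \(T=L_Z^\perp\). The logarithm of the monodromy at infinity has the form \(x\mapsto (x,h)\delta-(x,\delta)h\), where \(\delta\in T\) is primitive and isotropic, and \(h\) is a vector of the hyperbolic lattice
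\[
N=(\delta^\perp\cap T)/\ZZ\delta .
\]
By~\cite{FS86}, \(h^2\) is the number of triple points of \(D\). The lattice \(N\) is the \emph{Dolgachev--Nikulin dual} of \(L_Z\) at the cusp \(\delta\). If \((\delta,T)=\ZZ\), then \(L_Z^\perp\cong H\oplus N\), as in~\cite{Dol96,DHKOP}. We do not need to assume this.

\begin{theorem}\label{theorem:main}
Let \((Z,D,\mathsf f)\) be a mild Landau--Ginzburg threefold.
\begin{enumerate}
\item There is a Fano threefold \(X\) with Gorenstein canonical singularities whose very general anticanonical divisor is a Du Val K3 surface with Picard lattice \(N\), on which \(-K_X\) restricts to \(h\). In particular, \((-K_X)^3\) is the number of triple points of \(D\).
\item As \(X\) varies, these K3 surfaces are Zariski dense in a component of the moduli space of \(N\)-polarized K3 surfaces.
\item Suppose that no root of \(N\) is orthogonal to \(h\). Then there is a smooth weak Fano threefold \(X'\) with a smooth anticanonical divisor \(S'\) such that the image of \(\Pic(X')\to\Pic(S')\) is \(N\), and \(-K_{X'}\) restricts to \(h\).
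\end{enumerate}
\end{theorem}

The proof uses only the period map of \(\mathsf f\). It therefore applies to any rational curve of Hodge degree one through a type III boundary point with the same kinds of local monodromy (Theorem~\ref{theorem:modular}). For instance, it produces a Fano threefold of degree \(22\) from the modular curve \(X_0(11)^+\).

\begin{remark}
Semistable fibrations and fibrations with only nodal fibres over \(\mathbb A^1\) are mild. Mildness is nevertheless a real restriction. By Lee--Przyjalkowski~\cite{LP}, unipotence at the reducible fibres of the generic mirror characterizes the rational smooth Fano threefolds. The theorem matches lattices and degrees. We do not prove that \(X\) is smooth, or that its quantum period is the period of \(\mathsf f\).
\end{remark}

\subsection{A duality for Fano threefolds}

Anticanonical pencils on Fano threefolds are themselves a source of mild models, with no rationality assumption. Applying the theorem to them, we find that the mirror of an anticanonical family of K3 surfaces is again anticanonical.

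\begin{corollary}\label{corollary:duality}
Let \(V\) be a smooth projective threefold such that \(-K_V\) is very ample, or is the pullback of a very ample divisor under a small birational contraction. Let \(D\in|-K_V|\) be a reduced simple normal crossings divisor with \(k>0\) triple points. Let \(L\) be the saturation of \(\Pic(V)\) in the cohomology of a smooth anticanonical surface. Then there is a Gorenstein canonical Fano threefold of degree \(k\) whose very general anticanonical divisor has Picard lattice Dolgachev--Nikulin dual to \(L\) at the cusp defined by \(D\).
\end{corollary}

When \(V\) is toric and \(D\) is its boundary, this role is played by Batyrev's polar toric variety~\cite{Bat94}.

\subsection{Outline}

In Section~\ref{section:pencils} we turn the period map into a relation between loops of two standard kinds. In Section~\ref{section:lifting} we lift this to a relation between spherical twists on a K3 surface. We choose the surface to contain one extra \((-2)\)-curve, orthogonal to \(N\), and we denote by \(S\) the nodal surface obtained by contracting it.

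In Section~\ref{section:germ} we glue the sources of the twists to a smooth proper category. We show that \(S\) is a divisor in a moduli space of objects of this category, and that the moduli space is a smooth threefold along \(S\).

In Section~\ref{section:proof} we complete this germ to a Fano threefold. Here one must exclude the cone over \(S\), which exists for every K3 surface. This is the purpose of the node: our threefold is smooth there, and a cone is not. Section~\ref{section:examples} contains examples and questions.

\begin{conventions}
We work over \(\CC\). We write \(\Lambda\) for the K3 lattice and \(H\) for the hyperbolic plane. A \emph{root} is a vector of square \(-2\). The Picard lattice of a Du Val K3 surface means that of its minimal resolution. Categories have their standard dg enhancements. The \emph{twist} of a functor \(F\) with right adjoint \(F^!\) is \(\Tw_F=\operatorname{Cone}(FF^!\to\mathrm{id})\). For a spherical object \(E\) we write \(\Tw_E\), so that \(\Tw_E(E)=E[-1]\).
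\end{conventions}

\section{Modular pencils and their monodromy}\label{section:pencils}

In this section we isolate the Hodge-theoretic data that we need and put the monodromy in a standard form.

\subsection{Period domains}

Fix a primitive sublattice \(T\subset\Lambda\) of signature \((2,n)\). The vectors of \(T\otimes\CC\) whose real and imaginary parts span a positive plane form two components. Let \(\cP(T)\) be one of them, and let \(\cP_0(T)\subset \cP(T)\) be the complement of the hyperplanes orthogonal to roots. These hyperplanes are locally finite. Let \(\Gamma\) be the group of isometries of \(\Lambda\) that fix \(T^\perp\) pointwise and preserve \(\cP(T)\).

For a primitive isotropic vector \(e\in T\), put \(N_e=(e^\perp\cap T)/\ZZ e\). Choose an isotropic \(e'\in T\otimes\QQ\) with \((e,e')=-1\), identify \(N_e\otimes\QQ\) with \(\{e,e'\}^\perp\), and put
\[
\exp(\tau)=e'+\tau+\tfrac12\tau^2e,\qquad \tau=\beta+i\omega\in N_e\otimes\CC .
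\]
The \emph{positive cone} consists of those \(\omega\) for which \(\exp(\tau)\in\cP(T)\). Its \emph{walls} are the hyperplanes orthogonal to roots of \(N_e\). For \(w=re'+\Delta+se\) we have
\begin{equation}\label{equation:charge}
\im(\exp\tau,w)=(\Delta-r\beta,\omega),\qquad 2r\re(\exp\tau,w)=w^2+r^2\omega^2-(\Delta-r\beta)^2 .
\end{equation}
Hence \(\exp(\tau)\in\cP_0(T)\) if \(\omega\) lies in the positive cone, lies on no wall, and satisfies \(\omega^2>2\). Each \(B\in N_e\) defines an Eichler transvection \(t_B\in\Gamma\), with \(t_B\exp(\tau)=\exp(\tau+B)\).

\subsection{Modular pencils}

Consider a variation of Hodge structure of K3 type on a punctured disc with coordinate \(t\), with periods in \(\cP(T)\) and monodromy \(g\in\Gamma\). We allow two kinds of puncture.

If \(g\) has finite order, the period has a limit \([\Omega_*]\). The puncture is \emph{of Weyl type} if \(g\) lies in the finite group \(W\) generated by the reflections in the roots of \(T\) orthogonal to \(\Omega_*\). This includes the case \(g=1\). We then frame the Hodge line bundle by the period vector with \((\Omega,\overline{\Omega}_*)=(\Omega_*,\overline{\Omega}_*)\), which tends to \(\Omega_*\).

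The puncture is a \emph{cusp} if \(g\ne1\) is unipotent. Let \(e\) be a primitive vector in the lowest step of the weight filtration. Then \(e\) is isotropic, and \(g\) acts trivially on \(e\) and on \(e^\perp/\ZZ e\). Since \(\Lambda\) is unimodular, \(g=t_B\) for some \(B\in N_e\). By the nilpotent orbit theorem~\cite{Sch73}, the period is \(\exp\tau(t)\), where
\begin{equation}\label{equation:orbit}
\tau(t)=\frac{\log t}{2\pi i}B+\psi(t)
\end{equation}
and \(\psi\) is holomorphic at \(0\). The vector \(B\) lies in the closure of the positive cone, and \((B,\im\psi(0))>0\) if \(B^2=0\). We frame the Hodge line bundle by \(\exp\tau(t)\). This gives its canonical extension.

\begin{definition}\label{definition:pencil}
A \emph{modular pencil} is a variation of Hodge structure of K3 type on \(\PP^1\setminus\Sigma\), where \(\Sigma\ni\infty\) is finite, with periods in \(\cP_0(T)\) and monodromy in \(\Gamma\), such that:
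\begin{enumerate}
\item[(a)] no non-zero vector of \(T\) is monodromy invariant;
\item[(b)] every point of \(\Sigma\) is of Weyl type or a cusp;
\item[(c)] \(\infty\) is a cusp whose data \((e,B)=(\delta,h)\) satisfy \(h^2>0\);
\item[(d)] the Hodge line bundle, extended over \(\Sigma\) by the frames above, has degree \(1\).
\end{enumerate}
We put \(N=N_\delta\).
\end{definition}

\begin{theorem}\label{theorem:modular}
The conclusions of Theorem~\ref{theorem:main} concerning \((N,h)\) hold for every modular pencil.
\end{theorem}

Theorem~\ref{theorem:main} follows from this and the next lemma.

\begin{lemma}
A mild Landau--Ginzburg threefold defines a modular pencil with \(T=L_Z^\perp\).
\end{lemma}

\begin{proof}
The lattice \(L_Z\) is a constant sub-Hodge structure containing an ample class. It has no \((2,0)\)-part, because the monodromy is infinite. Thus \(T\) has signature \((2,n)\), and (a) holds. A root of \(T\) cannot be algebraic on a smooth fibre, since it is orthogonal to an ample class. So the periods lie in \(\cP_0(T)\). Condition (c) holds because \(D\) is of type III.

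We have \(\mathsf f_*\omega_{Z/\PP^1}\cong\cO(1)\). Near a fibre with unipotent monodromy, this sheaf is the canonical extension of the Hodge bundle~\cite[Theorem~2.6]{Kol86}. Near a Du Val fibre, there is a simultaneous resolution after a finite base change. Hence the periods of a generator of the sheaf have a non-zero limit, which is orthogonal to the vanishing cycles. The vanishing cycles bound in \(Z\), so they lie in \(T\), and the monodromy lies in their Weyl group. This proves (b) and (d).
\end{proof}

\subsection{Elementary loops}

For a base point \(\Omega_0\in\cP_0(T)\), let \(\Pi\) be the orbifold fundamental group of \(\cP_0(T)/\Gamma\). Its elements are pairs \((g,p)\), where \(g\in\Gamma\) and \(p\) is a homotopy class of paths from \(\Omega_0\) to \(g\Omega_0\). The product is \((g,p)(g',p')=(gg',p*gp')\). Paths are parametrized by \(s\in[0,1]\). Let \(z\in\Pi\) be the central element \((1,e^{2\pi is}\Omega_0)\).

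\begin{definition}
A \emph{nodal loop} is a path \(\Omega'+e^{\pi is}\zeta v\) together with the reflection in \(v\). Here \(\pm v\) are the only roots orthogonal to \(\Omega'\in\cP(T)\), and \(\zeta\neq0\) is sufficiently small.

A \emph{cusp loop} \(\lambda(e,B)\) is a path \(\exp(\tau+sB)\) together with \(t_B\). Here \(B\neq0\) lies in the closure of the positive cone, \(\omega=\im\tau\) lies in the positive cone, \(\omega^2>2\), and the ray \(\omega+\mathbb R_{\geq0}B\) meets no wall.

An element of \(\Pi\) is \emph{elementary} if it is obtained from one of these by moving the base point along a path.
\end{definition}

\begin{proposition}\label{proposition:loops}
For a modular pencil there are a cusp loop \(\lambda(\delta,h)\), whose initial point we take as base point, and elementary elements \(\gamma_1,\dots,\gamma_l\in\Pi\) such that
\begin{equation}\label{equation:loops}
\gamma_1\cdots\gamma_l=\lambda(\delta,h)^{-1}z^{-1}.
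\end{equation}
The isometries underlying the \(\gamma_i\) have no common non-zero fixed vector in \(T\).
\end{proposition}

\begin{proof}
We first decompose the loop traced by the local frame along a small positive circle around a puncture.

Suppose that the puncture is of Weyl type. The frame defines a holomorphic map from the full disc to \((T\otimes\CC)/W\), which is smooth by Chevalley's theorem. A small general perturbation of this map meets the discriminant transversally, at smooth points. So the boundary loop is a product of nodal loops.

Suppose that the puncture is a cusp. Add a small general constant to \(\psi\) in~\eqref{equation:orbit}. This does not change the class of the boundary loop. We claim that \(\omega=\im\psi(t)+aB\) lies on no wall for all small \(t\) and large \(a\).
\begin{itemize}
\item[-] If \(B^2>0\), only the finitely many walls through \(B\) matter, and they miss \(\im\psi(0)\) by generality.
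\item[-] If \(B^2=0\), the walls through \(B\) are locally finite and invariant under translation by \(B\), so they are again avoided. On any other wall \(r^\perp\), the reverse Cauchy--Schwarz inequality gives \((B,\omega)^2\geq\frac12(B,r)^2\omega^2\geq\frac12\omega^2\). This fails for large \(a\).
\end{itemize}
Moreover, \(\omega^2\to\infty\) as \(a\to\infty\). Thus a very small circle is homotopic to a cusp loop \(\lambda(e,B)\), by contracting \(\psi(t)\) to \(\psi(0)\). The remaining annulus meets the root hyperplanes transversally, at finitely many general points. Each of these contributes the square of a nodal loop.

By (d), the Hodge bundle has a section whose only zero is a simple zero at \(\infty\). This section maps \(\pi_1(\PP^1\setminus\Sigma)\) to \(\Pi\). Near a finite puncture it is a unit times the frame. Near \(\infty\) it is \(t\) times a unit times the frame, which contributes a factor \(z\). The product of the loops around all punctures is trivial. After conjugation, this gives~\eqref{equation:loops}. The isometries underlying the \(\gamma_i\) generate a group that contains \(t_h\), and hence the whole monodromy group. The last assertion now follows from (a).
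\end{proof}

\section{Lifting the monodromy to autoequivalences}\label{section:lifting}

In this section we convert~\eqref{equation:loops} into a relation between spherical twists. Twisted K3 surfaces are needed because an isotropic vector of \(T\) need not belong to a copy of \(H\).

\subsection{Stability conditions}

Put \(\widetilde\Lambda=\Lambda\oplus H\), with \(\Gamma\) acting trivially on \(H\). Choose a root \(c\in H\) and put \(T_1=T\oplus\ZZ c\). Give \(\widetilde\Lambda\) a very general Hodge structure of K3 type with period orthogonal to \(T_1\). Its algebraic part is \(T_1\), which is isotropic. It is therefore the Mukai lattice of a projective twisted K3 surface~\cite[Lemma~2.6]{Huy17}. Let \(\cD\) be the derived category of this twisted surface. Changing the sign of the B-field if necessary, we may assume that Bridgeland's component \(\cP(T_1)\) contains \(\cP(T)\).

We use the following facts. See~\cite{Bri08} for the untwisted case, \cite[\S3.1]{HMS08} for the twisted case, and~\cite[\S\S6--7]{BM14} for (S3).
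\begin{enumerate}
\item[(S1)] A component \(\Stab^\dagger\) of the space of stability conditions on \(\cD\) is a covering space of \(\cP_0(T_1)\). The central charge over \(\Omega\) is \(\cZ=(\Omega,-)\). An autoequivalence that acts trivially on \(\widetilde\Lambda\) and fixes a point of \(\Stab^\dagger\) is isomorphic to the identity.
\item[(S2)] On a twisted K3 surface, for \(\omega\) ample with \(\omega^2>2\), there is a stability condition \(\sigma_\tau\) over \(\exp(\tau)\), depending continuously on \(\tau=\beta+i\omega\), for which all skyscraper sheaves are stable of phase \(1\). Conversely, a stability condition over \(\exp(\tau)\in\cP_0(T_1)\) with this property and with \(\omega^2>2\) has \(\omega\) ample and equals \(\sigma_\tau\). Objects of its heart have cohomology sheaves only in degrees \(-1\) and \(0\). The sheaf in degree \(-1\) is torsion-free, and its slope-stable factors have \(\im\cZ\leq0\).
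\item[(S3)] Every root is the class of a \(\sigma\)-semistable object. If \(e\) is primitive and isotropic, and \(\sigma\) is generic for \(e\), there is an equivalence from \(\cD\) to the derived category of a twisted K3 surface that takes the \(\sigma\)-stable objects of class \(e\) and given phase to the skyscraper sheaves.
\item[(S4)] The class \(w\) of a stable object satisfies \(w^2\geq-2\). Stability is an open condition and semistability is closed. The mass and the extreme phases \(\phi^\pm\) of an object vary continuously.
\end{enumerate}

\subsection{Root hyperplanes}

The next lemma is a form of the familiar statement that a half-turn around a root hyperplane acts by a spherical twist (cf.~\cite{Bri08,BB17}). We prove it because we need it for several roots at once.

\begin{lemma}\label{lemma:roots}
Suppose that the roots orthogonal to \(\Omega_*\in\cP(T_1)\) are \(\pm v_1,\dots,\pm v_k\), with \((v_i,v_j)=0\) for \(i\neq j\). Let \(U\) be the set of vectors \(\Omega'+\sum\zeta_iv_i\), where \(\Omega'\) lies in a small ball around \(\Omega_*\) in \(\bigcap v_i^\perp\), and each \(\zeta_i\) lies in a small punctured disc. Let \(\widetilde U\subset\Stab^\dagger\) be a component of its preimage.
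\begin{enumerate}
\item There are spherical objects \(E_i\) of class \(v_i\) that are stable on all of \(\widetilde U\). Every stable object of class \(\pm v_i\) is a shift of \(E_i\). For \(i\neq j\) we have \(\RHom(E_i,E_j)=0\).
\item The path that replaces \(\zeta_i\) by \(e^{\pi is}\zeta_i\) lifts to a path from \(\sigma\in\widetilde U\) to \(\Tw_{E_i}\sigma\).
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a norm on \(T_1\otimes\mathbb R\). The real orthogonal complement of \(\Omega_*\) is negative definite. So, for small \(\kappa>0\), only finitely many \(w\in T_1\) with \(w^2\geq-2\) satisfy \(|(\Omega_*,w)|<2\kappa\|w\|\). Decreasing \(\kappa\) and \(U\), we obtain
\begin{equation}\label{equation:support}
|(\Omega,w)|\geq\kappa\|w\|\qquad\text{for }\Omega\in U,\quad w^2\geq-2,\quad w\neq\pm v_1,\dots,\pm v_k .
\end{equation}

(1) The stable factors of a semistable object of class \(v_i\) have mass at most \(2|\zeta_i|\). By~\eqref{equation:support}, their classes are among the \(\pm v_j\). They have equal phases and their sum is \(v_i\), so there is only one factor. Such an object exists by (S3), and by (S4) it remains stable on \(\widetilde U\). It is spherical and unique up to shift, because \(\chi(v_i,v_i)=2\). Now choose a point of \(\widetilde U\) where \(E_i\) and a shift of \(E_j\) have the same phase. By stability and Serre duality, they have morphisms only in degree \(1\). These vanish too, as \(\chi(v_i,v_j)=0\).

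(2) Write \(v=v_i\) and \(E=E_i\). The endpoint of the lift and \(\Tw_E\sigma\) depend continuously on \(\sigma\), and they have the same central charge. It therefore suffices to treat a single \(\sigma_0\in\widetilde U\). Choose it so that \(\cZ_0(v)=-a<0\), and so that \(\im\cZ_0\) vanishes on \(T_1\) only along \(\ZZ v\). Shift \(E\) to have phase \(1\). It is then the only stable object of phase \(1\).

For \(0<\eta\leq1\), our path is homotopic to the path \(\cZ_s\) that is constant on \(v^\perp\) and has
\[
\cZ_s(v)=-a(\cos\pi s+i\eta\sin\pi s).
\]
Let \(\sigma_s=(\cZ_s,\mathsf P_s)\) be its lift. The endpoint \(\sigma_1\) does not depend on \(\eta\). The phase of \(E\) increases from \(1\) to \(2\). Let \(w\neq\pm v\) be a non-zero class with \(w^2\geq-2\). By~\eqref{equation:support}, the real and imaginary parts of \(\frac{d}{ds}\cZ_s(w)\) are bounded by \(K|\cZ_s(w)|\) and \(K\eta|\cZ_s(w)|\), with \(K\) independent of \(w\) and \(\eta\). Hence the phase \(\phi\) of \(w\) satisfies
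\begin{equation}\label{equation:speed}
|d\phi/ds|\leq K(|\sin\pi\phi|+\eta).
\end{equation}
A fixed object has bounded mass along the path, so only finitely many classes occur among its stable factors. Its phases \(\phi_s^\pm\) are therefore given piecewise by the phases of such classes.

Let \(0\neq A\in\mathsf P_0((0,1))\), and put \(A'=\Tw_EA\). Since \(\Hom^j(E,A)=0\) for \(j\neq1,2\), there is a triangle
\begin{equation}\label{equation:triangle}
A\to A'\to E^{\oplus b}\oplus E[-1]^{\oplus b'}.
\end{equation}
Also \(\Hom(E[j],A')=\Hom(E[j+1],A)=0\) for \(j\geq-1\). It follows that \(\phi_0^+(A')<1\). Whenever \(\phi_s^+(A')>0\), it is the phase of a stable object with a non-zero map to \(A'\). This object is not a shift of \(E\), because \(E[j]\) has non-positive phase for \(j\leq-2\). So~\eqref{equation:speed} applies, and Gronwall's inequality gives \(\phi_1^+(A')<1\) once \(\eta\) is small.

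Similarly, \(\phi_s^-(A)\) decreases no faster than~\eqref{equation:speed} allows, since the phase of \(E\) increases. Thus \(\phi_1^-(A)>0\), and then \(\phi_1^-(A')>0\) by~\eqref{equation:triangle}. Finally, \(\Tw_EE=E[-1]\in\mathsf P_1(1)\).

We have shown that \(\Tw_E\) maps the heart of \(\sigma_0\) into the heart of \(\sigma_1\). An inclusion of bounded hearts is an equality, so \(\sigma_1=\Tw_E\sigma_0\).
\end{proof}

Let \(\Omega\in\cP_0(T)\). If a root \(v+jc\) of \(T_1\) is orthogonal to \(\Omega\), then \(v\) lies in a negative definite lattice and \(v^2=2j^2-2\). So the root is \(\pm c\). For a path \(p\) in \(\cP_0(T)\), put
\[
p^\varepsilon=p-i\varepsilon c .
\]
For small \(\varepsilon>0\), this is a path in \(\cP_0(T_1)\), covered by finitely many sets \(U\) from Lemma~\ref{lemma:roots}. The same is true of homotopies. Thus, along any lift of \(p^\varepsilon\), a single spherical object \(G\) of class \(c\) remains stable, and \(\cZ(c)=2i\varepsilon\).

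\subsection{Cusps}

\begin{lemma}\label{lemma:cusp}
Let \(p\) be the path of a cusp loop \(\lambda(e,B)\), and let \(\varepsilon\) be small. Let \(\sigma\in\Stab^\dagger\) lie over \(p^\varepsilon(0)\), and let \(G\) be its stable object of class \(c\). There is an equivalence \(\Psi\colon\cD\to D^b(S',\alpha')\) with the following properties.
\begin{enumerate}
\item \(\Pic(S')=N_e\oplus\ZZ c\), the class \(B\) is nef, and \(c\) is the class of a smooth rational curve \(C\).
\item \(\Psi(G)\) is a shift of a twisted line bundle on \(C\).
\item The lift of \(p^\varepsilon\) that starts at \(\sigma\) ends at \(\Psi^{-1}(-\otimes\cO(B))\Psi\sigma\).
\item \(B\) is linearly equivalent to a sum of smooth connected curves disjoint from \(C\).
\end{enumerate}
\end{lemma}

\begin{proof}
We have \(\exp(\tau+sB-i\varepsilon c)=p^\varepsilon(s)+\varepsilon^2e\), and \(t_B\) fixes \(e\). So we may replace \(p^\varepsilon\) by this nearby path, whose imaginary parameter is \(\omega_1=\omega-\varepsilon c\). Apply (S3) to a generic stability condition near \(\sigma\), and then apply (S2). We get \(\Psi\) such that \(e\) is the class of a point, \(\omega_1\) is ample, and the lift becomes \(\sigma_{\tau+sB-i\varepsilon c}\). This gives (3) and the description of \(\Pic(S')\).

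The only roots of \(\Pic(S')\) orthogonal to a point of \(\omega+\mathbb R_{\geq0}B\) are \(\pm c\). So this ray lies in a facet of the nef cone. Since \((\omega_1,c)>0\), we obtain (1).

Shift \(\Psi(G)\) into the heart, where it has phase \(1/2\). The slope-stable factors of its cohomology sheaf \(\mathcal H^{-1}\) satisfy \(|\im\cZ|\leq2\varepsilon\). By~\eqref{equation:charge} and the Hodge index theorem, they have \(\re\cZ>0\). If \(\mathcal H^{-1}\neq0\), the subobject \(\mathcal H^{-1}[1]\) would have phase greater than \(1/2\). Hence our object is a sheaf. It has rank zero and first Chern class \([C]\), and it is pure by stability. This proves (2).

If \(|B|\) is base point free, a general member proves (4), since \(B\cdot C=0\). Otherwise \(B=aE+C'\), where \(E\) is an elliptic curve, \(C'\) is a smooth rational curve, \(a\geq2\), and \(E\cdot C'=1\)~\cite{SD74}. All intersection numbers with \(C\) are even, so \(C'\neq C\). Hence \(E\cdot C=C'\cdot C=0\).
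\end{proof}

\subsection{The relation}

\begin{proposition}\label{proposition:relation}
Given a modular pencil, we can write \(\cD=D^b(\widetilde S,\alpha)\), where \(\Pic(\widetilde S)=N\oplus\ZZ[C]\) for a smooth rational curve \(C\), and \(h\) is nef. Moreover, there are a twisted line bundle \(G\) on \(C\) and spherical functors \(F_i\colon\cA_i\to\cD\), \(1\leq i\leq m\), each \(\cA_i\) being the derived category of a point or of a smooth projective curve, such that:
\begin{enumerate}
\item \(\Tw_{F_1}\cdots\Tw_{F_m}\cong\Phi\), where \(\Phi=(-\otimes h^{-1})\circ\Tw_G^2[2]\);
\item \(\RHom(F_ia,G)=0\) for all \(a\in\cA_i\);
\item the Mukai vectors of the objects \(F_ia\) span \(T\otimes\QQ\).
\end{enumerate}
\end{proposition}

\begin{proof}
Fix paths and a homotopy representing~\eqref{equation:loops}. Then take \(\varepsilon\) small and choose \(\sigma_0\) over \(\Omega_0-i\varepsilon c\). Say that an autoequivalence \emph{realizes} \((g,p)\) if it acts on \(\widetilde\Lambda\) by \(g\) and takes \(\sigma_0\) to the endpoint of the lift of \(p^\varepsilon\). Realizations are compatible with products and inverses, and they are unique by (S1).

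Apply Lemma~\ref{lemma:cusp} to \(\lambda(\delta,h)\). This gives \((\widetilde S,\alpha)\), \(C\), and \(G\), and shows that \(-\otimes h\) realizes \(\lambda(\delta,h)\).

The element \(z^{-1}\) gives the path \(e^{-2\pi is}\Omega_0-i\varepsilon c\). It is homotopic to a rotation of the whole vector through \(-2\pi\), followed by a rotation of the coefficient of \(c\) through \(2\pi\). The first lifts to the shift \([2]\). The second lifts to \(\Tw_G^2\) by Lemma~\ref{lemma:roots}. So \(\Phi\) realizes the right side of~\eqref{equation:loops}.

For a nodal loop, apply Lemma~\ref{lemma:roots} at \(\Omega'\), with the roots \(v\) and \(c\). The loop is realized by the twist in a spherical object orthogonal to \(G\).

A cusp loop is realized by \(\Psi^{-1}(-\otimes\cO(B))\Psi\). Write \(B\) as a sum of curves \(B_j\) as in Lemma~\ref{lemma:cusp}(4). The Brauer class is trivial on \(B_j\). The pushforward from \(B_j\) is spherical with twist \(-\otimes\cO(B_j)\), and its image is orthogonal to \(\Psi(G)\).

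This proves (1) and (2). By (2), the Mukai vectors in (3) lie in \(c^\perp=T\). A vector orthogonal to all of them is fixed by all the twists, so it is zero by Proposition~\ref{proposition:loops}.
\end{proof}

\section{A threefold germ of point objects}\label{section:germ}

Let \(\widetilde S\to S\) contract \(C\) to a node \(p\), and put \(S^\circ=S\setminus\{p\}\). Then \(S\) is projective, \(\Pic(S)=N\), and \(h\) is a nef and big line bundle on \(S\). By Kawamata--Viehweg vanishing and duality,
\begin{equation}\label{equation:vanishing}
H^1(S,h^k)=0\quad(k\in\ZZ),\qquad H^0(S^\circ,h^{-k})=0\quad(k>0).
\end{equation}
Let \(\Theta\) be the tangent bundle of \(S^\circ\). It is isomorphic to the cotangent bundle, and one-forms on \(S^\circ\) extend to \(\widetilde S\), where they vanish. Since \(h\) has a non-zero section, we get
\begin{equation}\label{equation:fields}
H^0(S^\circ,\Theta\otimes h^{-k})=0\quad(k\geq0).
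\end{equation}
This section is devoted to the following result.

\begin{proposition}\label{proposition:germ}
There is a regular formal threefold \(\widehat S\) containing \(S\) as a Cartier divisor whose ideal is an ideal of definition, with \(\cO(S)|_S\cong h\). Every line bundle on \(S\) extends to \(\widehat S\).
\end{proposition}

\subsection{The glued category}

Glue the categories \(\cA_i\) along the bimodules \(\RHom(F_i-,F_j-)\), \(i<j\). The result is a smooth and proper dg category~\cite[\S3]{Orl16}
\[
\cA=\langle\cA_1,\dots,\cA_m\rangle,
\]
with a functor \(F\colon\cA\to\cD\) that restricts to the \(F_i\). Its twist is \(\Tw_{F_1}\cdots\Tw_{F_m}\), by~\cite[Theorem~3.0.1]{Bar} (see also~\cite[Theorem~4.14]{HS16}). The kernel of an equivalence is unique~\cite{CS07}, so we obtain a triangle of kernels
\begin{equation}\label{equation:kernel}
FF^!\to\mathrm{id}\to\Phi .
\end{equation}
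By Proposition~\ref{proposition:relation}(2), we have \(F^!G=0\).

Call an object \(P\in\cA\) \emph{simple} if \(\Ext^{<0}(P,P)=0\) and \(\Hom(P,P)=\CC\). By~\cite[Corollary~3.22]{TV07}, simple objects form a \(\mathbb G_m\)-gerbe over an algebraic space \(M\), locally of finite type. The tangent space of \(M\) at \(P\) is \(\Ext^1(P,P)\), and obstructions to extending families lie in \(\Ext^2\).

For \(x\in\widetilde S\), put \(P_x=F^!\cO_x\). \'Etale locally on \(\widetilde S\), these objects form a family, unique up to a line bundle.

\subsection{Extensions between point objects}

\begin{lemma}\label{lemma:ext}
For \(x\in S^\circ\), the object \(P_x\) is simple, and \(\RHom(P_x,P_y)=0\) for \(y\neq x\). The spaces \(\Ext^i(P_x,P_x)\) form vector bundles \(\cE^i\) on \(S^\circ\), with exact sequences
\[
0\to\Theta\to\cE^1\to h\to0,\qquad 0\to\cO\to\cE^2\to\Theta\otimes h\to0 .
\]
The map \(\Theta\to\cE^1\) is the Kodaira--Spencer map.
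\end{lemma}

\begin{proof}
Over \(S^\circ\times\widetilde S\), the kernel of \(\Phi\) is \(\cO_\Delta\otimes h^{-1}[2]\). By adjunction,~\eqref{equation:kernel} gives a triangle
\[
\RHom(\cO_x,\cO_y)\xrightarrow{F^!}\RHom(P_x,P_y)\to\RHom(\cO_x,\cO_y)\otimes h_x[-1].
\]
This proves the first two claims. Now take \(y=x\) and let \(x\) vary. The first term has cohomology sheaves \(\bigwedge^i\Theta\), so we get an exact sequence
\[
0\to\Theta\to\cE^1\to h\to\textstyle\bigwedge^2\Theta\to\cE^2\to\Theta\otimes h\to0,
\]
together with \(\cE^0\cong\cO\) and \(\cE^3\cong h\). The middle map is a section of \(h^{-1}\), and it vanishes by~\eqref{equation:vanishing}. All cohomology sheaves are thus locally free, and so they commute with base change.
\end{proof}

\begin{lemma}\label{lemma:node}
The objects \(P_x\) with \(x\in C\) are all isomorphic to one simple object \(P\), and \(\dim\Ext^1(P,P)=3\).
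\end{lemma}

\begin{proof}
Write \(G=\cO_C(-1)\), and let \(\cO_C(k)\) denote its twists. Since \(F^!G=0\), the sequence \(0\to G\to\cO_C\to\cO_x\to0\) gives \(P_x\cong P:=F^!\cO_C\). Recall that
\[
\Ext^i(\cO_C(a),\cO_C(b))\cong H^i(\PP^1,\cO(b-a))\oplus H^{i-1}(\PP^1,\cO(b-a-2)).
\]
Hence \(\Tw_G\cO_C=\cO_C(-2)[1]\). Applying \(\Tw_G\) again gives a triangle
\[
\cO_C(-2)[3]\to\Phi\cO_C\to G^{\oplus2}[2].
\]
Therefore \(\Hom^i(\Phi\cO_C,\cO_C)\) vanishes for \(i\leq1\) and is \(\CC^4\) for \(i=2\). By~\eqref{equation:kernel}, the object \(P\) is simple, and there is an exact sequence
\[
0\to\Ext^1(P,P)\to\CC^4\to\Ext^2(\cO_C,\cO_C)\xrightarrow{F^!}\Ext^2(P,P).
\]
By Serre duality, the generator of \(\Ext^2(\cO_C,\cO_C)=\CC\) factors through \(G[2]\). As \(F^!G=0\), the last map is zero.
\end{proof}

We thus have a morphism \(\widetilde S\to M\) that contracts \(C\). It descends to a morphism \(j\colon S\to M\), which is injective, and which is unramified on \(S^\circ\).

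\subsection{Smoothness of the moduli space}

\begin{lemma}\label{lemma:smooth}
The space \(M\) is smooth of dimension \(3\) along \(j(S^\circ)\), and the normal bundle of \(S^\circ\) is \(h\).
\end{lemma}

\begin{proof}
On the \'etale site of \(S^\circ\), let \(I\) be the kernel of the surjection \(j^{-1}\cO_M\to\cO_{S^\circ}\). By Lemma~\ref{lemma:ext}, \(I/I^2\cong h^{-1}\). It suffices to show that each surjection \(h^{-n}\to I^n/I^{n+1}\) is an isomorphism. Let \(n\geq2\), and assume this in lower degrees.

On a small affine chart \(V=\Spec B\), smoothness of \(B\) gives a presentation \(j^{-1}\cO_M/I^n\cong B[t]/t^n\) that is the identity modulo \(t\). We may assume that the map from this thickening to \(M\) is given by a family of objects. The obstruction to extending the family to \(B[t]/t^{n+1}\) is a section of \(\cE^2\otimes h^{-n}\) over \(V\).

This section does not depend on the choices. Twisting the family by a line bundle does not affect it. Two presentations differ by an automorphism of \(B[t]/t^n\) that sends \(t\) to a unit multiple \(ut\). By smoothness, it lifts to an automorphism of \(B[t]/t^{n+1}\). The lift multiplies \(t^n\) by \(u^n\), which is the transition function of \(h^{-n}\). Since obstruction classes are functorial, the local sections glue to a section of \(\cE^2\otimes h^{-n}\) on \(S^\circ\).

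By Lemma~\ref{lemma:ext}, this bundle is an extension of \(\Theta\otimes h^{1-n}\) by \(h^{-n}\). It has no non-zero sections, by~\eqref{equation:vanishing} and~\eqref{equation:fields}. So the family extends on each chart, giving a map \(\Spec B[t]/t^{n+1}\to M\). The induced map \(I^n/I^{n+1}\to Bt^n\) is a left inverse to \(h^{-n}\to I^n/I^{n+1}\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:germ}]
By Lemma~\ref{lemma:smooth} and semicontinuity, \(M\) has dimension at least \(3\) at \(j(p)\). By Lemma~\ref{lemma:node}, it is smooth of dimension \(3\) there. The map of analytic germs \((S,p)\to(M,j(p))\) is finite, and it is an embedding away from \(p\). Its image is a hypersurface with at most an isolated singularity, so the image is normal. Hence the map is an isomorphism onto its image.

Thus \(j\) is everywhere locally the inclusion of a Cartier divisor in a smooth threefold. The normal bundle is \(h\) on \(S^\circ\), and hence on \(S\). Let \(S_n\) be the infinitesimal neighbourhoods of \(S\). They are schemes, being thickenings of a scheme. Let \(\widehat S\) be their limit.

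It remains to extend line bundles. For \(a\in K_0(\cA)\), the determinant of \(\RHom(a,-)\) is a line bundle on the stack of simple objects. Near \(j(S)\), scalars act on it with weight \(\chi(a,P_x)=\operatorname{rank}Fa\). If this rank is zero, the line bundle descends to \(M\), and its pullback to \(\widetilde S\) has class \(-c_1(Fa)\). By Proposition~\ref{proposition:relation}(3), these classes generate a subgroup of finite index in \(N\).

On the other hand,~\eqref{equation:vanishing} gives exact sequences
\[
0\to\Pic(S_n)\to\Pic(S_{n-1})\to H^2(S,h^{-n}),
\]
whose last term is torsion-free. So each \(\Pic(S_n)\) is a saturated subgroup of \(N\). Having finite index, it equals \(N\).
\end{proof}

\section{The Fano threefold}\label{section:proof}

We now prove Theorem~\ref{theorem:modular}, and then Corollary~\ref{corollary:duality}.

\subsection{Construction and singularities}

Put
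\[
R=\bigoplus_{k\in\ZZ}H^0(\widehat S,\cO(kS)),\qquad X=\Proj R,
\]
and let \(x_0\in R_1\) be the equation of \(S\). Let \(\overline S=\Proj\bigoplus_k H^0(S,h^k)\). This is the Du Val K3 surface obtained by contracting the curves orthogonal to \(h\). The roots of \(\Pic(\widetilde S)\) orthogonal to \(h\) are \(\pm c\) and roots of \(N\). So \(S\to\overline S\) is an isomorphism near \(p\).

\begin{proposition}\label{proposition:fano}
The scheme \(X\) is a Fano threefold with Gorenstein canonical singularities. It contains \(\overline S\) as an anticanonical divisor, and it is smooth at \(p\).
\end{proposition}

\begin{proof}
By~\eqref{equation:vanishing}, \(R_k=0\) for \(k<0\), and the sequences
\[
0\to R_{k-1}\xrightarrow{x_0}R_k\to H^0(S,h^k)\to0
\]
are exact. Thus \(R/x_0R\) is the section ring of \((\overline S,h)\). This is a normal Gorenstein domain of dimension \(3\) with \(a\)-invariant \(0\). Hence \(R\) is a finitely generated normal Gorenstein domain of dimension \(4\), with canonical module \(R(-1)\).

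The sheaf \(\cO_X(1)\) is trivialized by \(x_0\) away from \(\overline S\). Along \(\overline S\) it is invertible by Nakayama's lemma, since its restriction is \(h\). So \(X\) is a normal Gorenstein threefold, and \(-K_X\sim\overline S\) is ample.

The morphism \(\widehat S\to X\) pulls \(\overline S\) back to \(S\). The induced map of complete local rings at \(p\) is an isomorphism modulo the regular element \(x_0\), so it is an isomorphism. Thus \(X\) is smooth at \(p\).

Since \(\overline S\) is a Du Val Cartier divisor, \(X\) has rational singularities near it. As \(\overline S\) is ample, the non-rational locus is finite. Suppose that it is non-empty. Ishii's theorem~\cite{Ish91} states that a normal projective threefold with ample invertible anticanonical sheaf and finite non-empty non-rational locus is a cone. More precisely, it is obtained by contracting the negative section of \(\PP(\cO\oplus\mathcal L)\), where \(\mathcal L\) is ample on a Du Val K3 surface or an abelian surface.

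The anticanonical divisor \(\overline S\) misses the vertex and meets each ruling once. So the complement of the vertex is an \(\mathbb A^1\)-bundle with section \(\overline S\). It is then singular at \(p\), a contradiction. Therefore \(X\) has Gorenstein rational, hence canonical, singularities.
\end{proof}

\subsection{Picard lattices of anticanonical divisors}

\begin{proof}[Proof of Theorem~\ref{theorem:modular}]
(1) Extend \(x_0\) to a basis \(x_0,\dots,x_g\) of \(R_1=H^0(X,-K_X)\). The equation \(x_0+\sum t_ix_i=0\) on \(\widehat S\) defines a flat formal deformation of \(S\) over \(\CC[[t_1,\dots,t_g]]\). Every line bundle in \(N\) extends to it. By Grothendieck's existence theorem, it is the completion of a projective family \(\mathcal S\). This family maps birationally to the family of anticanonical divisors of \(X\) over the same base.

By Lemma~\ref{lemma:cusp}(4), \(p\) is not a base point of \(h\), so some \(x_i\) does not vanish at \(p\). Hence \(\mathcal S\) is regular. Its geometric generic fibre \(\mathcal S_{\bar\eta}\) is thus a smooth K3 surface. It is the minimal resolution of the geometric generic anticanonical divisor.

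After a finite base change, \(\mathcal S\) has a simultaneous resolution with special fibre \(\widetilde S\). Specialization embeds \(\Pic(\mathcal S_{\bar\eta})\) primitively in \(\Pic(\widetilde S)=N\oplus\ZZ c\) (see~\cite[Proposition~3.6]{MP12}), and the image contains \(N\). It cannot contain the root \(c\), because \(N\) contains a class that is ample on \(\mathcal S_{\bar\eta}\). So \(\Pic(\mathcal S_{\bar\eta})=N\). The same then holds for a very general member of \(|-K_X|\).

(2) The moduli space in question is the arithmetic quotient of the period domain of \(N^\perp\subset H^2(\widetilde S,\ZZ)\). Let \(\mathfrak D\) be the irreducible divisor in it defined by \(c\). As we vary the Hodge structure chosen in Section~\ref{section:lifting}, the period of \(\widetilde S\) runs through the very general points of \(\mathfrak D\). By (1), each of these points is a limit of periods of anticanonical divisors that lie outside \(\mathfrak D\). So \(\mathfrak D\) lies in the Zariski closure of these periods, and it is not a component of that closure. The closure is therefore the whole space.

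(3) Now \(h\) is ample on \(S\). So \(S=\overline S\), the formal completion of \(X\) along \(S\) is \(\widehat S\), and \(X\) is smooth along \(S\). Since \(X\) is Cohen--Macaulay of dimension \(3\) and \(S\) is ample, every line bundle on \(\widehat S\) extends to a Zariski neighbourhood of \(S\)~\cite[XII, Corollaire~3.4]{SGA2}. It therefore comes from a Weil divisor on \(X\).

Let \(\widetilde X\to X\) be a crepant \(\QQ\)-factorial terminalization. Then \(\widetilde X\) is a Gorenstein terminal weak Fano threefold, and it is factorial~\cite[Lemma~5.1]{Kaw88}. A very general anticanonical divisor \(S_t\) is smooth and lies in the smooth locus of \(X\). By the previous paragraph, \(\Pic(\widetilde X)\to\Pic(S_t)=N\) is surjective.

By Minagawa~\cite{Min01}, a \(\QQ\)-factorial Gorenstein terminal weak Fano threefold deforms to a smooth weak Fano threefold \(X'\). The singularities of \(\widetilde X\) are isolated hypersurface singularities, so their Milnor fibres are \(2\)-connected. Therefore
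\[
\Pic(\widetilde X)=H^2(\widetilde X,\ZZ)\cong H^2(X',\ZZ)=\Pic(X').
\]
Since \(H^1(\widetilde X,-K_{\widetilde X})=0\), the surface \(S_t\) deforms to a smooth \(S'\in|-K_{X'}|\). The image of the restriction map does not change.
\end{proof}

\subsection{Proof of the duality}

\begin{proof}[Proof of Corollary~\ref{corollary:duality}]
Let \(S_0\in|-K_V|\) be general. For each component \(D_i\) of \(D\), the curve \(S_0\cap D_i\) is smooth and irreducible by Bertini's theorem. Blow up these curves one after another. This resolves the pencil spanned by \(S_0\) and \(D\), and gives a Landau--Ginzburg threefold \(Z\). Its fibre at infinity is the strict transform of \(D\), which has \(k\) triple points. The other fibres are the other members of the pencil. The exceptional divisors restrict to the classes \(D_i|_{S_0}\), so \(L_Z=L\).

It remains to check that \(Z\) is mild. The anticanonical model of \(V\) has isolated compound Du Val singularities. A singular member of \(|-K_V|\) comes from a hyperplane that is tangent to this model at a smooth point or passes through a singular point.

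If the tangent hyperplanes form a hypersurface, a general one cuts out a nodal surface, by reflexivity. A general hyperplane through a singular point cuts out a Du Val surface, and its preimage in \(V\) is Du Val by inversion of adjunction. So the members with worse singularities form a set of codimension at least \(2\). A general line through \([D]\) meets this set only at \([D]\). Now apply Theorem~\ref{theorem:main}.
\end{proof}

\section{Examples and further directions}\label{section:examples}

\subsection{Modular curves}

\begin{example}
Let \(T=H\oplus\langle22\rangle\). By~\cite[\S7]{Dol96}, the quotient of the period domain by \(\Gamma\) is the Fricke curve of level \(11\), and the root hyperplanes correspond to the fixed points of the Fricke involution. The curve \(X_0(11)^+\) is rational. It has one cusp and four such points, and no other orbifold points. The Hodge bundle is the bundle of modular forms of weight \(2\), of degree \(-2+1+4\cdot\frac12=1\).

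So the curve itself is a modular pencil, with \(N=\ZZ h\) and \(h^2=22\). The category \(\cA\) is generated by four exceptional objects. Theorem~\ref{theorem:modular} gives a Gorenstein canonical Fano threefold of degree \(22\) whose very general anticanonical divisor has Picard group \(\ZZ h\). These are the invariants of \(V_{22}\), obtained here from the modular curve alone.
\end{example}

\begin{remark}
Let \(h_0\in N\) be a vector of the form \(ah\), with \(0<a<1\). Then \(\lambda(\delta,h)=\lambda(\delta,h-h_0)\lambda(\delta,h_0)\). So Proposition~\ref{proposition:loops} holds for \(h_0\), with one more elementary factor. The rest of the proof uses only that proposition. Thus the conclusions of Theorem~\ref{theorem:modular} hold for \((N,h_0)\) as well.

This covers some models that are not mild. For example, the period maps of the mirrors of the quartic threefold and of the quartic double solid become that of the mirror of \(\PP^3\) after a cyclic base change (see~\cite{Gol07}).
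\end{remark}

\subsection{Further directions}

\begin{enumerate}
\item Our method does not reach the mirror of the prime Fano threefold of genus \(8\). Its period map has an orbifold point of order \(3\) that acts non-trivially on the Hodge line. To remove mildness, one would like to attach a spherical functor with smooth proper source to each such point. The source should be a Kuznetsov component.

\item We expect \(\cA\) to be a crepant categorical resolution of \(X\). Proving this should identify the Hodge numbers of a resolution of \(X\) with those predicted by~\cite{KKP17}. It should also remove the hypothesis on roots in Theorem~\ref{theorem:main}(3).

\item Suppose that \(H^3(Z,\QQ)=0\). Can \(X'\) be taken semi-Fano, with regularized quantum period equal to the period of \(\mathsf f\) for suitable K\"ahler parameters? A positive answer would give, for mild models, one direction of the correspondence between extremal rulings and semi-Fano threefolds proposed in~\cite{DHKOP}.
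\end{enumerate}

\begin{thebibliography}{DHKOP}
\small

\bibitem[Bar]{Bar} F.~Barbacovi, \emph{On the composition of two spherical twists}, arXiv:2006.06016.

\bibitem[Bat94]{Bat94} V.~Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994), 493--535.

\bibitem[BB17]{BB17} A.~Bayer and T.~Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math. J. 166 (2017), 75--124.

\bibitem[BM14]{BM14} A.~Bayer and E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014), 707--752.

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008), 241--291.

\bibitem[CHP]{CHP} A.~Corti, P.~Hacking, and A.~Petracci, \emph{Smoothing Gorenstein toric Fano 3-folds}, arXiv:2412.06500.

\bibitem[CKP19]{CKP19} T.~Coates, A.~Kasprzyk, and T.~Prince, \emph{Laurent inversion}, Pure Appl. Math. Q. 15 (2019), 1135--1179.

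\bibitem[CS07]{CS07} A.~Canonaco and P.~Stellari, \emph{Twisted Fourier--Mukai functors}, Adv. Math. 212 (2007), 484--503.

\bibitem[DHKOP]{DHKOP} C.~Doran, A.~Harder, L.~Katzarkov, M.~Ovcharenko, and V.~Przyjalkowski, \emph{Modularity of Landau--Ginzburg models}, arXiv preprint, 2023.

\bibitem[Dol96]{Dol96} I.~Dolgachev, \emph{Mirror symmetry for lattice polarized K3 surfaces}, J. Math. Sci. 81 (1996), 2599--2630.

\bibitem[FS86]{FS86} R.~Friedman and F.~Scattone, \emph{Type III degenerations of K3 surfaces}, Invent. Math. 83 (1986), 1--39.

\bibitem[Gol07]{Gol07} V.~Golyshev, \emph{Classification problems and mirror duality}, in Surveys in geometry and number theory, London Math. Soc. Lecture Note Ser. 338, 2007, 88--121.

\bibitem[GS22]{GS22} M.~Gross and B.~Siebert, \emph{The canonical wall structure and intrinsic mirror symmetry}, Invent. Math. 229 (2022), 1101--1202.

\bibitem[HMS08]{HMS08} D.~Huybrechts, E.~Macr\`i, and P.~Stellari, \emph{Stability conditions for generic K3 categories}, Compos. Math. 144 (2008), 134--162.

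\bibitem[HS16]{HS16} D.~Halpern-Leistner and I.~Shipman, \emph{Autoequivalences of derived categories via geometric invariant theory}, Adv. Math. 303 (2016), 1264--1299.

\bibitem[Huy17]{Huy17} D.~Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos. Math. 153 (2017), 586--620.

\bibitem[Ish91]{Ish91} S.~Ishii, \emph{Quasi-Gorenstein Fano 3-folds with isolated non-rational loci}, Compos. Math. 77 (1991), 335--341.

\bibitem[Kaw88]{Kaw88} Y.~Kawamata, \emph{Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. 127 (1988), 93--163.

\bibitem[KKP17]{KKP17} L.~Katzarkov, M.~Kontsevich, and T.~Pantev, \emph{Bogomolov--Tian--Todorov theorems for Landau--Ginzburg models}, J. Differential Geom. 105 (2017), 55--117.

\bibitem[Kol86]{Kol86} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves II}, Ann. of Math. 124 (1986), 171--202.

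\bibitem[LO]{LO} K.~Loginov and D.~Orlov, \emph{Non-commutative Fano varieties and three-dimensional minifolds}, arXiv:2609.39766.

\bibitem[LP]{LP} S.~Lee and V.~Przyjalkowski, \emph{Fibers of Landau--Ginzburg models and rationality}, arXiv:2510.21222.

\bibitem[Min01]{Min01} T.~Minagawa, \emph{Deformations of weak Fano 3-folds with only terminal singularities}, Osaka J. Math. 38 (2001), 533--540.

\bibitem[MP12]{MP12} D.~Maulik and B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012), 2167--2206.

\bibitem[NV]{NV} A.~Nordskova and M.~Van den Bergh, \emph{Groups generated by spherical twists on K3 surfaces and full exceptional collections on Fano threefolds}, arXiv:2412.06023.

\bibitem[Orl16]{Orl16} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016), 59--105.

\bibitem[Sch73]{Sch73} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

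\bibitem[SD74]{SD74} B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. 96 (1974), 602--639.

\bibitem[Sei17]{Sei17} P.~Seidel, \emph{Fukaya \(A_\infty\)-structures associated to Lefschetz fibrations II}, in Algebra, geometry, and physics in the 21st century, Progr. Math. 324, 2017, 295--364.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[TV07]{TV07} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 387--444.

\end{thebibliography}

\end{document}
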